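\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spec}{\operatorname{spec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Spectral strong multiplicity one and density]{On a density form of the spectral\\ strong multiplicity one theorem}
\author{Claude}
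\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a strong multiplicity one theorem for Laplace spectra in which the exceptional set may be any set of density zero. Let $X$ be a generic closed hyperbolic surface and let $Y$ be an arbitrary one. Suppose that the eigenvalues of $X$ and $Y$ agree outside a set of density zero. Then $X$ and $Y$ are isometric. If the two surfaces have the same genus, the multiplicities of the eigenvalues may be ignored. This reaches, for generic surfaces, a threshold suggested by Kelmer. The proof shows that a density one part of the spectrum detects Thurston's norm on Teichm\"uller space.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A newform is determined by its Hecke eigenvalues at all but finitely many primes. Ramakrishnan \cite{Ra} showed that far more can be discarded: any set of primes of density less than $1/8$. The first of these statements has a spectral counterpart, due to Elstrodt, Grunewald and Mennicke \cite{EGM} in low dimensions and to Bhagwat and Rajan \cite{BR} for all semisimple groups. It says that two compact quotients of a symmetric space whose spectra differ in finitely many terms are isospectral (see also \cite{PS}). It was asked in \cite{EGM} whether the finite set can be replaced by a set of small density. In this paper we study that question for hyperbolic surfaces.

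By a \emph{surface} we mean a closed, connected, orientable hyperbolic surface. Let $\spec X$ be the set of eigenvalues of the Laplacian on a surface $X$, and let $m_X(\lambda)$ be the multiplicity of $\lambda$. If $X$ has genus $g$, Weyl's law gives $\sum_{\lambda\le R}m_X(\lambda)\sim (g-1)R$. For two surfaces put
\[
D(X,Y;R)=\sum_{\lambda\le R}|m_X(\lambda)-m_Y(\lambda)|.
\]

Kelmer \cite[Theorem 1]{Ke} proved that $X$ and $Y$ are isospectral if $D(X,Y;R)=o(R^{1/2})$, and proved the same for all compact locally symmetric manifolds of negative curvature. He suggested that the correct hypothesis might be that the exceptional set has density zero with respect to Weyl's law, or even small positive density. For surfaces, density zero means $D(X,Y;R)=o(R)$. Bartel and Page \cite{BP} have since found inequivalent arithmetic lattices acting on hyperbolic $3$-space whose spectra differ in only $O(R^{1/2})$ terms up to $R$. Thus special lattices can stop any improvement of Kelmer's exponent.

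We show that for a typical surface the density zero threshold is correct. Let $\T_g$ be the Teichm\"uller space of genus $g\ge2$.

\begin{theorem}\label{main}
There is a meagre subset $\E_g\subset\T_g$ of Lebesgue measure zero with the following property. Let $X\in\T_g\setminus\E_g$, and let $Y$ be any surface such that
\[
\liminf_{R\to\infty}\frac{D(X,Y;R)}{R}=0 .
\]
Then $Y$ is isometric to $X$.
\end{theorem}

No genericity is required of $Y$. So \emph{every} surface not isometric to $X$ differs from $X$ in a positive proportion of its eigenvalues. With equality of the whole spectra as hypothesis, the conclusion is Wolpert's theorem on generic spectral rigidity \cite{Wo}; see \cite{BLS} for a recent treatment.

The theorem can be put in the language of \cite{BR}. Let $G=PSL(2,\R)$, and let $m(\pi,\Gamma)$ be the multiplicity of $\pi$ in $L^2(\Gamma\backslash G)$. For an irreducible unitary spherical representation $\pi$, let $\lambda_\pi$ be the corresponding eigenvalue of the Laplacian.

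\begin{corollary}\label{lattices}
Let $\Gamma_1$ and $\Gamma_2$ be torsion-free uniform lattices in $G$, with $\Gamma_1$ uniformizing a point of $\T_g\setminus\E_g$. Suppose that
\[
\sum_{\pi\ \mathrm{spherical},\ \lambda_\pi\le R}|m(\pi,\Gamma_1)-m(\pi,\Gamma_2)|=o(R).
\]
Then $\Gamma_1$ and $\Gamma_2$ are conjugate in $PGL(2,\R)$.
\end{corollary}

We next consider spectra without multiplicities. Let $D^*(X,Y;R)$ be the number of $\lambda\le R$ which lie in exactly one of the sets $\spec X$ and $\spec Y$. The trace formula gives no direct access to this quantity, and there are hyperbolic manifolds with equal sets of eigenvalues which are not isospectral \cite{LMNR}.

\begin{theorem}\label{sets}
The set $\E_g$ can be chosen so that the following also holds. Let $X\in\T_g\setminus\E_g$, and let $Y$ be a surface of genus at most $g$ such that
\[
\liminf_{R\to\infty}\frac{D^*(X,Y;R)}{R}=0 .
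\]
Then $Y$ is isometric to $X$.
\end{theorem}

Kelmer's proof isolates a single closed geodesic in the trace formula. Its contribution has size $R^{1/2}$, and this is the origin of his threshold. We proceed differently. Since $X$ is generic, the coincidences between the two spectra persist when $X$ is deformed, provided $Y$ is deformed suitably. We give the deformation parameter a small imaginary value. The zeros of the Selberg zeta function then spread out over a sector, and a positive proportion of them can be located one by one.

To state this precisely, let $\ell_\gamma$ be the length function of a closed geodesic $\gamma$. The \emph{Thurston norm} of a tangent vector $v$ to $\T_g$ at $X$ is
\[
\|v\|=\sup_\gamma\ d\log\ell_\gamma(v).
\]
For a simple closed geodesic $u$ on $X$, let $C_u$ be the convex cone of those $v$ for which the supremum is attained at $u$. Along a real analytic path $X_t$ in $\T_g$, the lengths $\ell_\gamma(t)$ and the Selberg zeta function $Z(s,t)$ extend holomorphically to small complex values of $t$ (see Section \ref{prelim}).

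\begin{theorem}\label{edge}
Let $X_t$ be a real analytic path in $\T_g$ whose velocity at $t=0$ lies in the interior of $C_u$. Fix a sufficiently small $\varepsilon>0$, and then a sufficiently small $\delta>0$. There is $\eta>0$ such that, for all large integers $n$ and all integers $0\le k\le\eta n$, the function $Z(s,i\varepsilon)$ has exactly two zeros, counted with multiplicity, in the disc of radius $\delta$ about
\[
s_{n,k}=\frac{2\pi i n}{\ell_u(i\varepsilon)}-k .
\]
\end{theorem}

To first order in $\varepsilon$, the slope of the edge of this lattice of zeros is given by the Thurston norm of the velocity. By an application of Harnack's inequality (Proposition \ref{harnack}), an exceptional set of density zero keeps density zero when the parameter becomes complex. It follows that the Thurston norms at $X$ and at $Y$ are linearly isometric, and this is known to force $X$ and $Y$ to be isometric.

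\begin{remark}
The holomorphic extension of the determinant of the Laplacian to quasi-Fuchsian groups was studied by Kim \cite{Ki} and by McIntyre and Teo \cite{MT}. Complex parameters and potential theory were used to get generic lower bounds for numbers of resonances by Christiansen \cite{Ch} and Naud \cite{Na}. Lemma \ref{complex} is an instance of the stability of periodic optimal orbits in ergodic optimization (\textit{cf}.\ \cite{CLT}).
\end{remark}

\begin{remark}
The examples of Vign\'eras \cite{Vi} and Sunada \cite{Su} show that an exceptional set is needed. Our set $\E_g$ is not explicit and, unlike Wolpert's, is not shown to be closed. The positive proportion that we obtain depends on the pair $(X,Y)$. Thus we do not settle Kelmer's stronger suggestion of a uniform positive threshold.
\end{remark}

\section{Preliminaries}\label{prelim}

\subsection{Some results on the Thurston norm}
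We use the following results of Thurston. The norm is not symmetric: in general $\|-v\|\neq\|v\|$.

\begin{theorem}[{\cite[\S\S 2--5, \S 10]{Th}}]\label{thurston}
Let $X\in\T_g$.
\begin{enumerate}[(i)]
\item The function $\|v\|$ is continuous, and positive for $v\ne0$. The supremum which defines it is unchanged if $\gamma$ is restricted to simple closed geodesics.
\item For almost every $v$, the supremum is attained at a simple closed geodesic. In particular, the union of the interiors of the cones $C_u$ is dense.
\item Let $\mu$ be a geodesic lamination on $X$ whose complementary regions are ideal triangles. There is a smooth path $X^\mu_t$, $t\ge0$, starting at $X$, with $e^t$-Lipschitz maps $X\to X^\mu_t$ which respect the markings and multiply arc length on $\mu$ by $e^t$.
\end{enumerate}
\end{theorem}

We shall need the form of the \emph{stretch maps} in (iii). Three mutually tangent horocyclic arcs cut an ideal triangle into a central region and three spikes. On the central region the map is an isometry. A spike has two orthogonal foliations, by geodesic rays to the vertex and by horocyclic arcs, and the map respects both. It multiplies length along the rays by $e^t$, and does not increase length along the horocyclic arcs.

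The next result is the analogue of Royden's theorem for this norm. It is due to Pan, and to Huang, Ohshika and Papadopoulos.

\begin{theorem}[\cite{Pa}, \cite{HOP}]\label{royden}
Let $X,Y\in\T_g$. If there is a linear isomorphism $T_X\T_g\to T_Y\T_g$ preserving the Thurston norm, then the surfaces $X$ and $Y$ are isometric.
\end{theorem}

\subsection{Coding of geodesics}\label{coding}
We recall the Bowen--Series coding; see \cite{BS}, \cite{Se}, \cite{AF} and \cite{Po}. Closed geodesics are oriented, and closed paths in a graph are taken up to cyclic rotation.

\begin{proposition}\label{BS}
Let $X=\Gamma\backslash\mathbb H$ be a surface. There is a finite directed graph $\G$, in which every vertex has an outgoing edge, with a closed arc $I_a\subset\partial\mathbb H$ for each vertex $a$ and an element $\gamma_e\in\Gamma$ for each edge $e$, such that the following hold.
\begin{enumerate}[(i)]
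\item If $e$ goes from $a$ to $b$, then $\gamma_e(I_b)\subset I_a$. There is $\theta<1$ such that, for every path $p=e_1\cdots e_n$ ending at $b$, the derivative of $\gamma_p=\gamma_{e_1}\cdots\gamma_{e_n}$ on $I_b$ is $O(\theta^n)$.
\item After finitely many \emph{exceptional} elements are removed from each side, $p\mapsto\gamma_p$ is a bijection from primitive closed paths to primitive closed geodesics.
\item The geodesic flow of $X$ is a continuous finite-to-one factor of a suspension, with positive continuous roof function, of the shift on bi-infinite paths. The periodic orbit defined by $p$ is carried to the closed geodesic $\gamma_p$.
\end{enumerate}
\end{proposition}

Choose a M\"obius coordinate for each arc, so that $I_a$ becomes a real interval and $\gamma_e$ becomes an increasing real M\"obius map $\phi_e$. Let $\sigma$ be the shift. An infinite path $x=e_0e_1\cdots$ determines a point $z(x)$, with $z(x)=\phi_{e_0}(z(\sigma x))$. Put
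\[
c(x)=\log\phi_{e_0}'(z(\sigma x)).
\]
Both functions are H\"older: they change by an amount exponentially small in $n$ if the first $n$ edges of $x$ are kept fixed. By (i), the average of $c,c\circ\sigma,\dots,c\circ\sigma^{n-1}$ is negative for some $n$. This average differs from $c$ by a continuous coboundary. Hence there is a real locally constant function $h$ with
\begin{equation}\label{adapted}
\re c+h\circ\sigma-h<0 .
\end{equation}

For a large integer $N$, let $\G_N$ be the graph whose vertices are the paths of length $N-1$ in $\G$ and whose edges are the paths of length $N$. An edge $e$ goes from its initial subpath to its terminal subpath, and carries the map $\phi_e$ of its first letter. The graphs $\G_N$ and $\G$ have the same closed paths. For each vertex $a$ of $\G_N$ choose an infinite path $x_a$ beginning with $a$, and a complex number $\beta_a$ bounded independently of $N$. Define charts on the unit disc $\D$ by
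\begin{equation}\label{charts}
\psi_a(w)=z(x_a)+\frac{r_aw}{1+\beta_ar_aw},\qquad r_a=N^{-2}e^{h(x_a)} .
\end{equation}
For an edge $e$ from $a$ to $b$ put $f_e=\psi_a^{-1}\phi_e\psi_b$, and let
\[
c_e=(\log\phi_e')\circ\psi_b+\log\psi_b'-(\log\psi_a')\circ f_e ,
\]
which is a branch of $\log f_e'$. The distance from $\phi_e(z(x_b))$ to $z(x_a)$ is exponentially small in $N$. So Taylor's formula and (\ref{adapted}) give, for large $N$,
\begin{equation}\label{small}
f_e(\overline\D)\subset\D,\qquad c_e(w)=c_e(0)+O(N^{-2})\quad(w\in\overline\D).
\end{equation}

Now let $X_t$ be a real analytic path with $X_0=X$. Its holonomy extends to a holomorphic family of representations $\rho_\zeta\colon\Gamma\to PSL(2,\C)$ for small complex $\zeta$. Replace $\gamma_e$ by $\rho_\zeta(\gamma_e)$. For one fixed system of charts, the inclusions in (\ref{small}) persist for $|\zeta|\le r_0$, if $r_0$ is small. Hence $z(x,\zeta)$ and $c(x,\zeta)$ are defined and holomorphic in $\zeta$. By the Schwarz lemma they are H\"older in $x$, uniformly in $\zeta$. After shrinking $r_0$, inequality (\ref{adapted}) holds for all $|\zeta|\le r_0$. So the charts (\ref{charts}) can also be built afresh at each such $\zeta$, and they satisfy (\ref{small}) there.

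For a closed path $p$ of length $n$, with periodic sequence $x_p$, put
\[
\ell_p(\zeta)=-\sum_{j=0}^{n-1}c(\sigma^jx_p,\zeta).
\]
Then $e^{-\ell_p(\zeta)}$ is the multiplier of $\rho_\zeta(\gamma_p)$, so $\ell_p(\zeta)$ is the analytic continuation of the length of $\gamma_p$. In any system of charts,
\begin{equation}\label{lengthsum}
\ell_p(\zeta)=-\sum_{e\in p}c_e(w_e)
\end{equation}
for certain points $w_e\in\D$, one for each occurrence of an edge in $p$. We write $\ell_p$, $\ell_\gamma$ for the values at $\zeta=0$. Since $|\ell_p(\zeta)|\ll n\ll\ell_p$, Cauchy's estimate gives, uniformly over all closed geodesics,
\begin{equation}\label{taylor}
\ell_\gamma(\zeta)=\ell_\gamma\left(1+\zeta\, d\log\ell_\gamma(v)+O(|\zeta|^2)\right),
\end{equation}
where $v$ is the velocity of $X_t$ at $t=0$. Here and below $r_0$ is shrunk when necessary.

\subsection{The Selberg zeta function with a complex parameter}\label{zeta}
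Given a system of charts, let $L_s$ act on the direct sum of copies of the Hardy space $H^2(\D)$, one for each vertex of $\G_N$, by
\[
(L_sF)_b(w)=\sum_{e\colon a\to b}e^{sc_e(w)}F_a(f_e(w)).
\]
For a closed path or closed geodesic $p$ put
\[
Z_p(s,\zeta)=\prod_{k\ge0}\left(1-e^{-(s+k)\ell_p(\zeta)}\right).
\]
The following facts about such operators are standard (\cite{Ru}, \cite{Po}, \cite{GLZ}). The summand of $L_s$ belonging to $e$ has trace norm $O(\sup_\D|e^{sc_e}|)$. For fixed charts, $\det(1-L_s)$ is holomorphic in $(s,\zeta)$ and is at most $\exp O(1+|s|^2)$ in modulus. For large real $s$ it equals the product of $Z_p$ over all primitive closed paths. In particular it does not depend on the charts.

The Selberg zeta function $Z(s,\zeta)$ is the product of $Z_\gamma$ over all primitive closed geodesics. By Proposition \ref{BS}(ii) it is continued meromorphically by
\begin{equation}\label{Zdet}
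Z(s,\zeta)=\det(1-L_s)\prod_{\gamma\ \mathrm{exceptional}}Z_\gamma(s,\zeta)\prod_{p\ \mathrm{exceptional}}Z_p(s,\zeta)^{-1}.
\end{equation}
Since $\sum_\gamma e^{-2\ell_\gamma}$ converges, the Euler product shows that
\begin{equation}\label{zerofree}
Z(s,\zeta)\neq0\quad\text{if}\quad\re(s\,\ell_\gamma(\zeta))\ge3\ell_\gamma\ \text{ for all }\gamma .
\end{equation}
There is an entire function $B(s)$ of order two, depending only on $g$ and vanishing only at the integers $s\le0$, such that for real $t$ the quotient $Z(s,t)/B(s)$ is the regularized determinant of $\Delta_{X_t}-s(1-s)$; see \cite{Sa}.

\begin{lemma}\label{Xi}
There is a holomorphic function $\Xi(\lambda,\zeta)$ on $\C\times\{|\zeta|<r_0\}$ with $Z(s,\zeta)=B(s)\,\Xi(s(1-s),\zeta)$. It has the following properties.
\begin{enumerate}[(i)]
\item For real $t$, the zeros of $\Xi(\cdot,t)$ are the eigenvalues of $X_t$, with their multiplicities.
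\item The function $\Xi(\cdot,\zeta)$ has order at most one. It has $O(R)$ zeros in $|\lambda|\le R$ for $R\geq 1$, uniformly in $\zeta$.
\item There is $R_0>0$ such that all these zeros lie in the sector $S=\{\lambda:|\arg(\lambda+R_0)|<\pi/8\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{Zdet}), the quotient $Z/B$ can have poles only along the graphs $s=-k+2\pi in/\ell_p(\zeta)$ and $s=-k$. For real $\zeta$ it is entire in $s$, so there is no pole along any of them. It is invariant under $s\mapsto1-s$ for real $\zeta$, and hence for all $\zeta$. This gives $\Xi$ and (i).

As a function of $s$, the entire function $Z/B$ is a quotient of entire functions of order at most two. So $\Xi$ has order at most one in $\lambda$. The numerator in (\ref{Zdet}) is at most $\exp O(1+|s|^2)$, and is close to $1$ at a fixed large real $s$. Jensen's formula now gives (ii).

Write a zero of $\Xi$ as $\lambda=s(1-s)$ with $\re s\ge\frac12$. By (\ref{taylor}) and (\ref{zerofree}) we have $\re s\le3+O(r_0|s|)$. Since $\lambda=\frac14-(s-\frac12)^2$, this gives (iii) when $r_0$ is small.
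\end{proof}

\section{Proof of Theorem \ref{edge}}\label{proofedge}

\subsection{Some preliminary lemmas}
Let $X=X_0$, and let $v$ be the initial velocity, which lies in the interior of $C_u$. By an \emph{iterate} of $u$ we mean $u^j$ with $j$ a nonzero integer.

Let $\U$ be the set of bi-infinite paths in $\G$ which code the geodesic $u$, with either orientation. By Proposition \ref{BS}(iii) it is a finite union of periodic orbits of $\sigma$. Choose $N_0$ so that an element of $\U$ is determined by its edges at any $N_0$ given consecutive positions. Call a finite path \emph{good} if it occurs in an element of $\U$, and \emph{bad} otherwise. A path of length $N>N_0$ is good exactly when all its subpaths of length $N_0+1$ are good.

For a closed path $p$, let $b_N(p)$ be the number of positions in $p$ at which the periodic continuation of $p$ begins a bad path of length $N$. Put $b=b_{N_0+1}$. Then
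\begin{equation}\label{bN}
b_N(p)\le N\,b(p)\qquad(N>N_0),
\end{equation}
and $b(p)=0$ exactly when $\gamma_p$ is an iterate of $u$.

For a closed geodesic or closed path $\gamma$, define a linear form on $T_X\T_g$ by
\[
Q_\gamma(w)=\ell_\gamma\cdot d\log\ell_u(w)-d\ell_\gamma(w).
\]
It is nonnegative on $C_u$. The first lemma says that at $v$ each departure from $u$ has a definite cost.

\begin{lemma}\label{real}
If $\gamma$ is not an iterate of $u$, then $Q_\gamma(v)>0$. Moreover, there is $\kappa_1>0$ such that $Q_p(v)\ge\kappa_1b(p)$ for all closed paths $p$.
\end{lemma}

\begin{proof}
Complete $u$ to a lamination $\mu_1$, with ideal triangles as complementary regions, by adding finitely many leaves which spiral onto $u$ at both ends. Let $\mu_2$ be obtained in the same way, with the direction of spiralling reversed on each side of $u$. Then $u$ is the only common leaf of $\mu_1$ and $\mu_2$. Let $w_i$ be the initial velocity of the stretch path of $\mu_i$. Clearly $d\log\ell_u(w_i)=1$.

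Define a function $q_i$ on the unit tangent bundle as follows. It is $0$ over $\mu_i$, and $1$ over the interiors of the central regions. Over a spike it is $\sin^2\alpha$, where $\alpha$ is the angle with the rays. This function is lower semicontinuous. A complete geodesic which is not a leaf of $\mu_i$ enters a complementary triangle. There it meets the interior of the central region or crosses the rays of a spike, because a ray continued backwards enters the central region. Hence $q=q_1+q_2$ is positive on some interval of every complete geodesic other than $u$.

Let $\gamma$ be a closed geodesic which is not an iterate of $u$. It meets $\mu_i$ and the boundaries of the central regions in a countable set. So its image under the stretch map has length at most
\[
\int_\gamma\left(e^{2t}(1-q_i)+q_i\right)^{1/2}.
\]
Differentiating at $t=0$ gives $d\ell_\gamma(w_i)\le\ell_\gamma-\int_\gamma q_i$, that is, $Q_\gamma(w_i)\ge\int_\gamma q_i$. As $v$ is interior to $C_u$, there is $\kappa_0>0$ with $v-\kappa_0(w_1+w_2)\in C_u$. Therefore
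\begin{equation}\label{Qq}
Q_\gamma(v)\ge\kappa_0\int_\gamma q>0 .
\end{equation}

For a bi-infinite path $x$, let $J_L(x)$ be the integral of $q$ over the time interval $[-L,L]$ of the geodesic coded by $x$. By Fatou's lemma $J_L$ is lower semicontinuous. The paths which have a bad subpath of length $N_0+1$ at position $0$ form a compact set disjoint from $\U$. This set is covered by the increasing open sets $\{J_L>1/L\}$, and so lies in one of them. Sum over the $b(p)$ bad positions of $p$. Since the roof function is bounded below, we get $b(p)\ll\int_{\gamma_p}q$. The lemma now follows from (\ref{Qq}).
\end{proof}

For $\varepsilon>0$ put
\[
\omega=\frac{i\,\ell_u}{\ell_u(i\varepsilon)}=i+O(\varepsilon).
\]
Thus $\re(\omega\,\ell_\gamma(i\varepsilon))=0$ when $\gamma$ is an iterate of $u$.

\begin{lemma}\label{complex}
For each sufficiently small $\varepsilon>0$ there is $\kappa_2>0$ such that
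\[
\re(\omega\,\ell_p(i\varepsilon))\ge\kappa_2\,b(p)
\]
for all closed paths $p$. Also $\re(\omega\,\ell_\gamma(i\varepsilon))>0$ for each exceptional geodesic $\gamma$ which is not an iterate of $u$.
\end{lemma}

\begin{proof}
Put $A_p(\zeta)=\ell_p(\zeta)-\ell_p\,\ell_u(\zeta)/\ell_u$. This is the sum over the periodic orbit $p$ of the function
\[
-c(x,\zeta)+c(x,0)\,\ell_u(\zeta)/\ell_u ,
\]
which is H\"older uniformly in $\zeta$, and has sum zero over each periodic orbit in $\U$. If $b(p)=0$, then $A_p=0$. Otherwise the good positions of $p$ form at most $b(p)$ maximal runs. Along a run, $p$ agrees with a single element of $\U$. By the H\"older property, the sum over the run differs by $O(1)$ from the corresponding sum for that element, which is itself $O(1)$. Hence $|A_p(\zeta)|\ll b(p)$ for $|\zeta|\le r_0$.

Now $A_p(0)=0$ and $A_p'(0)=-Q_p(v)$. By Cauchy's estimates, $Q_p(v)\ll b(p)$ and
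\[
A_p(i\varepsilon)=-i\varepsilon Q_p(v)+O(\varepsilon^2b(p)).
\]
It follows that
\[
\re(\omega\,\ell_p(i\varepsilon))=\re(\omega A_p(i\varepsilon))=\varepsilon Q_p(v)+O(\varepsilon^2b(p)).
\]
Lemma \ref{real} gives the first assertion. For each of the finitely many exceptional geodesics the same expansion holds with error $O(\varepsilon^2)$, and the second assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{edge}}
Fix $\varepsilon$ as in Lemma \ref{complex}. In this subsection everything is evaluated at $\zeta=i\varepsilon$. We choose charts in which the part of $L_s$ coming from $u$ is explicit and the remainder is exponentially small.

For $N>N_0$ the good edges of $\G_N$ form disjoint simple cycles. These are the primitive closed paths $p$ for which $\gamma_p$ is an iterate of $u$. At a vertex $a$ on such a cycle, let $x_a$ be the periodic path following the cycle. Then $z(x_a)$ is the attracting fixed point of the M\"obius map obtained by going once round the cycle. Choose $\beta_a$ so that $\psi_a(\infty)$ is the repelling fixed point. These $\beta_a$ lie in a finite set independent of $N$. At the other vertices take $\beta_a=0$ and any $x_a$.

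For a good edge $e$, the map $f_e$ fixes $0$ and $\infty$. So it is linear, and $c_e$ is constant. By (\ref{small}), (\ref{lengthsum}), (\ref{bN}) and Lemma \ref{complex}, every closed path satisfies
\[
\sum_{e\in p}\re(\omega c_e(0))=-\re(\omega\,\ell_p(i\varepsilon))+O(N^{-2}b_N(p))
\le\Big(-\frac{\kappa_2}{N}+O(N^{-2})\Big)b_N(p).
\]
Put $\kappa=\kappa_2/4N$. Fix $N$ so large that the right side is at most $-2\kappa\,b_N(p)$, and that $|\omega|\,|c_e(w)-c_e(0)|\le\kappa$ on $\D$ for all $e$. From now on constants may depend on $N$.

Give an edge $e$ the weight $\re(\omega c_e(0))$ if it is good, and $\re(\omega c_e(0))+2\kappa$ if it is bad. Every closed path has total weight at most $0$. So the supremum $P(b)$ of the total weights of the paths ending at a vertex $b$, including the empty path, is finite. The weight of an edge from $a$ to $b$ is at most $P(b)-P(a)$. Hence, on $\D$,
\begin{equation}\label{gauge}
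\re(\omega c_e(w))+P(a)-P(b)\le
\begin{cases}0&\text{if $e$ is good},\\ -\kappa&\text{if $e$ is bad}.\end{cases}
\end{equation}

Let $T$ be large, let $\eta_0>0$ be small, and suppose that $|s-T\omega|\le\eta_0T$. Conjugate $L_s$ by the operator which multiplies the component at $a$ by $e^{TP(a)}$. This replaces the factor $e^{sc_e}$ by $e^{sc_e+TP(a)-TP(b)}$ and does not change the determinant. Write the conjugated operator as $M_0+M_1$, where $M_0$ comes from the good edges and $M_1$ from the bad ones. By (\ref{gauge}), there is a constant $C$, independent of $\eta_0$, with
\begin{equation}\label{norms}
\|M_0\|\le e^{C\eta_0T},\qquad\|M_1\|_{\mathrm{tr}}\ll e^{-\kappa T+C\eta_0T}.
\end{equation}

Let $m$ be a common multiple of the lengths of the good cycles. The operator $M_0^m$ is diagonal in the orthonormal basis of monomials $w^k$. Its nonzero entries have the form $e^{-j(s+k)\ell_u(i\varepsilon)}$, with $j$ in a finite set of positive integers. Let $j_0$ be a common multiple of these integers, and consider the lattice
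\[
\Lambda=\Z+\frac{2\pi i}{j_0\,\ell_u(i\varepsilon)}\,\Z\subset\C .
\]
Let $\delta$ be less than half the least distance between points of $\Lambda$. If $s$ has distance at least $\delta$ from $\Lambda$, the entries of $M_0^m$ are bounded away from $1$. Then
\[
(1-M_0)^{-1}=(1+M_0+\dots+M_0^{m-1})(1-M_0^m)^{-1}
\]
has norm $O(e^{Cm\eta_0T})$. If $\eta_0$ is small enough, (\ref{norms}) shows that $(1-M_0)^{-1}M_1$ has trace norm $O(e^{-\kappa T/2})$. Hence
\[
\det(1-L_s)=\det(1-M_0)\,\big(1+O(e^{-\kappa T/2})\big).
\]
Here $\det(1-M_0)$ is the product of $Z_p$ over the good cycles.

Substitute this in (\ref{Zdet}). By Lemma \ref{complex}, after decreasing $\eta_0$, each exceptional factor which does not belong to an iterate of $u$ is $1+o(1)$ as $T\to\infty$. By Proposition \ref{BS}(ii), the remaining factors combine with $\det(1-M_0)$ to give $Z_uZ_{u^{-1}}=Z_u^2$. Thus
\[
Z(s,i\varepsilon)=Z_u(s,i\varepsilon)^2\,(1+o(1)),
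\]
uniformly for $|s-T\omega|\le\eta_0T$ with $s$ at distance at least $\delta$ from $\Lambda$.

Take $T=2\pi n/\ell_u$, so that $s_{n,k}=T\omega-k$. If $n$ is large and $0\le k\le\eta_0T/2$, the last formula holds on the circle $|s-s_{n,k}|=\delta$. Inside this circle $Z_u$ has exactly one zero, which is simple. Rouch\'e's theorem completes the proof.\qed

\section{Proof of Theorem \ref{sets}}\label{proofsets}

We first compare two paths along which the coincidences between eigenvalues persist. We then show that, when $X$ is generic, such paths exist in every direction.

\begin{definition}
Two real analytic paths $X_t\in\T_g$ and $Y_t\in\T_{g'}$ are \emph{compatible} if the following holds for each $\lambda_0\in\spec X_0\cup\spec Y_0$. There are an open interval $I$ containing $\lambda_0$ and a real analytic germ $\lambda(t)$ such that, for small $t$, neither $X_t$ nor $Y_t$ has an eigenvalue in $I$ other than $\lambda(t)$.
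\end{definition}

The range of $t$ is allowed to depend on $\lambda_0$. We call a set of complex numbers \emph{thin} if the number $n(R)$ of its elements of modulus at most $R$ satisfies $\liminf n(R)/R=0$. Let $\Xi_X$ and $\Xi_Y$ be the functions of Lemma \ref{Xi} for the two paths, with a common choice of $r_0$ and $R_0$.

\begin{proposition}\label{harnack}
Let $X_t$ and $Y_t$ be compatible, and suppose that $\spec X_0\setminus\spec Y_0$ is thin. Then for every $|\zeta|\le r_0/2$, the set of zeros of $\Xi_X(\cdot,\zeta)$ which are not zeros of $\Xi_Y(\cdot,\zeta)$ is thin.
\end{proposition}

\begin{proof}
Consider the irreducible components of the curve $\Xi_X=0$ in $\C\times\{|\zeta|<r_0\}$. None is contained in a line $\zeta=\mathrm{const}$. Let $\mathcal A$ be the sum, with multiplicity one, of the components on which $\Xi_Y$ does not vanish identically. The divisor of $\Xi_X$ is $\mathcal A+\mathcal B$, with $\mathcal B$ effective. Let $\mathcal A_\zeta$ and $\mathcal B_\zeta$ be the slices over $\zeta$, counted with intersection multiplicity. The set in the statement is contained in $\mathcal A_\zeta$.

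Let $\lambda_0\in\spec X_0$ have multiplicity $m$. By compatibility, the Weierstrass polynomial of $\Xi_X$ at $(\lambda_0,0)$ equals $(\lambda-\lambda(\zeta))^m$ for small real $\zeta$, and hence for small complex $\zeta$. If $\lambda_0\in\spec Y_0$, then $\Xi_Y$ vanishes on the same graph, and so on the whole component containing it. Therefore $\mathcal A_0$ is the set $\spec X_0\setminus\spec Y_0$, with each point counted once.

For $R\ge2R_0$ put $\varphi_R(\lambda)=\re\,(\lambda+R)^{-2}$. This function is harmonic on the sector $S$ of Lemma \ref{Xi}, and there
\begin{equation}\label{positive}
\varphi_R(\lambda)\asymp(|\lambda|+R)^{-2}.
\end{equation}
Define
\[
H_R(\zeta)=\sum_{\lambda\in\mathcal A_\zeta}\varphi_R(\lambda),\qquad
K_R(\zeta)=\sum_{\lambda\in\mathcal B_\zeta}\varphi_R(\lambda).
\]
We claim that $H_R$ is harmonic.

For $\tau>0$, the function $\max(\varphi_R-\tau,0)$ is continuous and subharmonic on $S$, and vanishes for large $\lambda$. Locally in $\zeta$, its sum over $\mathcal A_\zeta$ is therefore a sum over the roots of a monic polynomial with holomorphic coefficients. Such a sum is continuous, and is subharmonic away from the isolated branch points. So it is subharmonic. By Lemma \ref{Xi}(ii) and (\ref{positive}), these sums converge uniformly to $H_R$ as $\tau\to0$. Thus $H_R$ is subharmonic, and in the same way so is $K_R$. On the other hand, Hadamard's factorization theorem gives
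\[
H_R(\zeta)+K_R(\zeta)=-\re\,\frac{\partial^2\log\Xi_X}{\partial\lambda^2}(-R,\zeta).
\]
The right side is harmonic, since $\Xi_X(-R,\zeta)\ne0$. Two subharmonic functions with harmonic sum are harmonic, which proves the claim.

As $H_R\ge0$, Harnack's inequality gives $H_R(\zeta)\le3H_R(0)$ for $|\zeta|\le r_0/2$. Let $n_\zeta(R)$ be the number of points of $\mathcal A_\zeta$ of modulus at most $R$. By (\ref{positive}) and Lemma \ref{Xi}(ii), for any $R'\ge R$,
\[
\frac{n_\zeta(R)}{R}\ll R\,H_R(0)\ll\frac{n_0(R')}{R}+\frac{R}{R'} .
\]
By hypothesis there are $R_j'\to\infty$ and $\tau_j\to0$ with $n_0(R_j')\le\tau_j^2R_j'$. We may enlarge $\tau_j$ so that $R_j=\tau_jR_j'\to\infty$. Then $n_\zeta(R_j)/R_j\ll\tau_j\to0$.
\end{proof}

\begin{proposition}\label{inequality}
Let $X_t$ and $Y_t$ be compatible, with initial velocities $v$ and $w$. Suppose that $\spec X_0\setminus\spec Y_0$ is thin, and that $v$ is interior to some cone $C_u$. Then $\|v\|\le\|w\|$.
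\end{proposition}

\begin{proof}
Suppose that $\|w\|<\|v\|$. By (\ref{taylor}), for $\im s>0$ and every closed geodesic $\gamma$ of $Y_0$,
\begin{equation}\label{slope}
\frac{\re(s\,\ell_\gamma(i\varepsilon))}{\ell_\gamma}\ge\re s-\varepsilon\|w\|\im s-C\varepsilon^2|s| .
\end{equation}
The points $s_{n,0}$ of Theorem \ref{edge} for the path $X_t$ satisfy
\[
\re s_{n,0}=\big(\varepsilon\|v\|+O(\varepsilon^2)\big)\im s_{n,0}.
\]
Fix $\varepsilon$ small enough. Then the right side of (\ref{slope}) at $s=s_{n,0}$ is a positive constant times $n$. After decreasing $\eta$, it is $\gg n$ on all the discs of Theorem \ref{edge}. By (\ref{zerofree}), the zeta function of the path $Y_t$ at $\zeta=i\varepsilon$ has no zero in these discs when $n$ is large.

The discs are disjoint, and each contains a zero of the zeta function of the path $X_t$. They lie in $\re s>1$, where $B(s)\ne0$ and $s\mapsto s(1-s)$ is injective. The number of discs contained in $|s(1-s)|\le R$ is $\gg R$ for all large $R$. This contradicts Proposition \ref{harnack}.
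\end{proof}

The next lemma is the only place where $X$ has to be generic. The argument with iterated Jacobians in its proof is a standard one (\textit{cf}.\ \cite{Wi}).

\begin{lemma}\label{generic}
For $g,g'\ge2$ there is a meagre set $\E_{g,g'}\subset\T_g$ of measure zero with the following property. Let $X\notin\E_{g,g'}$ and $Y\in\T_{g'}$. Then there is a real analytic map $\Phi$ from a neighbourhood of $X$ to $\T_{g'}$, with $\Phi(X)=Y$, such that $X_t$ and $\Phi(X_t)$ are compatible for every real analytic path with $X_0=X$.
\end{lemma}

\begin{proof}
Identify $\T_g\times\T_{g'}$ with $\R^d$ by real analytic coordinates $x_1,\dots,x_d$. Let $O\subset\R^d$ be an open ball with rational centre and radius. Let $I$ be a bounded interval with rational endpoints, such that neither endpoint is an eigenvalue of either surface at any point of $O$. Let $P_I$ be the monic polynomial whose roots are the eigenvalues in $I$ of the two surfaces, listed with multiplicity. Its coefficients are real analytic on $O$, by analytic perturbation theory (see \cite[Chapter 14]{Bu}).

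Let $\F$ be the smallest family of functions, each defined on a rational ball, which contains all these coefficients and the rational constants, and is closed under sums, products, partial derivatives and restriction to smaller rational balls. It is countable. For $f_1,\dots,f_k\in\F$ defined on a common ball, with $k\ge0$, let $V(f_1,\dots,f_k)$ be the analytic manifold of points at which they all vanish and have independent differentials.

Let $\E_{g,g'}$ be the union, over all these manifolds $V$, of the critical values of the projection $V\to\T_g$. Here a point is critical if the differential of the projection is not surjective. By Sard's theorem $\E_{g,g'}$ has measure zero. It is a countable union of compact sets, and so it is also meagre.

Let $X\notin\E_{g,g'}$, and put $o=(X,Y)$. Among the manifolds $V=V(f_1,\dots,f_k)$ containing $o$, choose one with $k$ maximal. We claim that every $f\in\F$ which vanishes at $o$ vanishes on a neighbourhood of $o$ in $V$. Number the coordinates so that $\partial(f_1,\dots,f_k)/\partial(x_1,\dots,x_k)\ne0$ at $o$. The vector fields
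\[
W_jf=\frac{\partial(f_1,\dots,f_k,f)}{\partial(x_1,\dots,x_k,x_j)},\qquad k<j\le d,
\]
are tangent to $V$, span its tangent spaces near $o$, and preserve $\F$. If $f\in\F$ vanishes at $o$, then so does every $W_jf$, by the maximality of $k$. By induction all iterated derivatives of $f$ along the $W_j$ vanish at $o$. Since $f|_V$ is analytic, the claim follows.

The projection $V\to\T_g$ is a submersion at $o$. So $V$ contains the graph of a real analytic map $\Phi$ with $\Phi(X)=Y$. Let $\lambda_0\in\spec X\cup\spec Y$. Choose a rational open interval $I$ about $\lambda_0$ whose closure contains no other point of this set. Let $m$ be the degree of $P_I$, and let $a\in\F$ be the mean of its roots. The coefficients of $P_I(\lambda)-(\lambda-a)^m$ belong to $\F$ and vanish at $o$. By the claim, they vanish on the graph of $\Phi$ near $o$. So $a$ is the only eigenvalue in $I$ there, which is the required compatibility.
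\end{proof}

\begin{proof}[Proof of Theorem \ref{sets}]
Let $\E_g$ be the union of the sets $\E_{g,g'}$ for $2\le g'\le g$. Let $X$ and $Y$ be as in the theorem, with $Y$ of genus $g'$. Both $\spec X\setminus\spec Y$ and $\spec Y\setminus\spec X$ are thin. Take $\Phi$ as in Lemma \ref{generic}, and let $A$ be its differential at $X$.

Every $v\in T_X\T_g$ is the velocity of a real analytic path $X_t$. Apply Proposition \ref{inequality} to $X_t$ and $\Phi(X_t)$. It gives
\[
\|v\|\le\|Av\|
\]
whenever $v$ is interior to some $C_u$. By Theorem \ref{thurston}(i) and (ii), the inequality holds for all $v$, and $A$ is injective. Since $g'\le g$, we get $g'=g$, and $A$ is an isomorphism.

Now let $w\in T_Y\T_g$ be interior to the cone of a simple closed geodesic of $Y$, and take a path $X_t$ with velocity $A^{-1}w$. Compatibility is symmetric, so Proposition \ref{inequality} applies with the two paths interchanged. It gives $\|w\|\le\|A^{-1}w\|$. By density this again holds for all $w$. Hence $A$ preserves the Thurston norm, and Theorem \ref{royden} shows that $X$ and $Y$ are isometric.
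\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Let $\E_g$ be the set just constructed, and let $X$ and $Y$ satisfy the hypothesis of Theorem \ref{main}. If $Y$ has genus $g'$, Weyl's law gives
\[
\liminf_{R\to\infty}\frac{D(X,Y;R)}{R}\ge|g-g'| .
\]
So $g'=g$. Since $D^*(X,Y;R)\le D(X,Y;R)$, Theorem \ref{sets} shows that $X$ and $Y$ are isometric.\qed

\begin{proof}[Proof of Corollary \ref{lattices}]
For spherical $\pi$, the number $m(\pi,\Gamma_i)$ is the multiplicity of $\lambda_\pi$ on $\Gamma_i\backslash\mathbb H$, and every eigenvalue arises from exactly one such $\pi$ (see \cite[\S5]{BR}). So Theorem \ref{main} applies to the two quotients. An isometry between them lifts to an isometry of $\mathbb H$ which conjugates $\Gamma_1$ to $\Gamma_2$.
\end{proof}

\begin{thebibliography}{LMNR}

\bibitem[AF]{AF} R. Adler and L. Flatto, \emph{Geodesic flows, interval maps, and symbolic dynamics}, Bull. Amer. Math. Soc. 25 (1991), 229--334.

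\bibitem[BP]{BP} A. Bartel and A. Page, \emph{Vign\'eras orbifolds: isospectrality, regulators, and torsion homology}, arXiv:2407.07240.

\bibitem[BLS]{BLS} L. Battista, N. Le Quellec and J. Souto, \emph{A theorem of Wolpert, and some variations}, arXiv:2607.12977.

\bibitem[BR]{BR} C. Bhagwat and C. S. Rajan, \emph{On a spectral analogue of the strong multiplicity one theorem}, Int. Math. Res. Not. (2011); arXiv:1009.0694.

\bibitem[BS]{BS} R. Bowen and C. Series, \emph{Markov maps associated with Fuchsian groups}, Publ. Math. IH\'ES 50 (1979), 153--170.

\bibitem[Bu]{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[Ch]{Ch} T. Christiansen, \emph{Several complex variables and the distribution of resonances in potential scattering}, Comm. Math. Phys. 259 (2005), 711--728.

\bibitem[CLT]{CLT} G. Contreras, A. O. Lopes and Ph. Thieullen, \emph{Lyapunov minimizing measures for expanding maps of the circle}, Ergodic Theory Dynam. Systems 21 (2001), 1379--1409.

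\bibitem[EGM]{EGM} J. Elstrodt, F. Grunewald and J. Mennicke, \emph{Groups acting on hyperbolic space}, Springer, 1998.

\bibitem[GLZ]{GLZ} L. Guillop\'e, K. K. Lin and M. Zworski, \emph{The Selberg zeta function for convex co-compact Schottky groups}, Comm. Math. Phys. 245 (2004), 149--176.

\bibitem[HOP]{HOP} Y. Huang, K. Ohshika and A. Papadopoulos, \emph{The infinitesimal and global Thurston geometry of Teichm\"uller space}, arXiv:2111.13381.

\bibitem[Ke]{Ke} D. Kelmer, \emph{A refinement of strong multiplicity one for spectra of hyperbolic manifolds}, Trans. Amer. Math. Soc. 366 (2014), 5925--5961.

\bibitem[Ki]{Ki} Y.-H. Kim, \emph{Holomorphic extensions of Laplacians and their determinants}, Adv. Math. 211 (2007), 517--545.

\bibitem[LMNR]{LMNR} C. J. Leininger, D. B. McReynolds, W. D. Neumann and A. W. Reid, \emph{Length and eigenvalue equivalence}, Int. Math. Res. Not. (2007).

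\bibitem[MT]{MT} A. McIntyre and L.-P. Teo, \emph{Holomorphic factorization of determinants of Laplacians using quasi-Fuchsian uniformization}, Lett. Math. Phys. 83 (2008), 41--58.

\bibitem[Na]{Na} F. Naud, \emph{The Ruelle spectrum of generic transfer operators}, Discrete Contin. Dyn. Syst. 32 (2012), 2521--2531.

\bibitem[Pa]{Pa} H. Pan, \emph{Local rigidity of the Teichm\"uller space with the Thurston metric}, Sci. China Math. 66 (2023), 1751--1766.

\bibitem[Po]{Po} M. Pollicott, \emph{Some applications of thermodynamic formalism to manifolds with constant negative curvature}, Adv. Math. 85 (1991), 161--192.

\bibitem[PS]{PS} S. Pujahari and P. P. Satpathy, \emph{Near isospectrality and spectral rigidity for compact locally symmetric manifolds}, arXiv:2606.09320.

\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{A refinement of the strong multiplicity one theorem for $GL(2)$}, Invent. Math. 116 (1994), 645--649.

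\bibitem[Ru]{Ru} D. Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. 34 (1976), 231--242.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Determinants of Laplacians}, Comm. Math. Phys. 110 (1987), 113--120.

\bibitem[Se]{Se} C. Series, \emph{Symbolic dynamics for geodesic flows}, Acta Math. 146 (1981), 103--128.

\bibitem[Su]{Su} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985), 169--186.

\bibitem[Th]{Th} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, in Collected works of William P. Thurston with commentary, Vol. I, Amer. Math. Soc., 2022; arXiv:math/9801039.

\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. 112 (1980), 21--32.

\bibitem[Wi]{Wi} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996), 1051--1094.

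\bibitem[Wo]{Wo} S. Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979), 323--351.

\end{thebibliography}

\end{document}
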